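\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corol}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\st}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}}

\title{Almost sure blow-up for the stochastic wave equation\\ with a bounded coefficient in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
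\maketitle

\noindent{\bf Abstract:} We consider the stochastic wave equation on $\R^d$ with vanishing initial data. The noise is white in time, and its spatial covariance is the Riesz kernel $|z|^{-\beta}$, $0<\beta<1$. The solution is known to be H\"older continuous for every Lipschitz coefficient if $d\le3$, and for affine coefficients in every dimension. We prove that these results have no common extension. Given $k$, in every sufficiently high dimension there are coefficients, arbitrarily close to the constant $1$ in $\mathcal C^k$, for which the solution is almost surely not locally in $L^p$ when $p$ is large. For a system of two equations, the coefficient can be taken uniformly elliptic with bounded derivatives of all orders. The singularities are created by the noise, through a supercritical branching cascade of focusing waves.

\section{Introduction}

The first question about a solution of a stochastic partial differential equation, once it has been constructed, is whether it is a continuous function. For equations with Lipschitz coefficients, one expects the same answer as for additive noise. In this paper we show that this expectation is wrong for the wave equation in high dimensions.

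We study the equation
\begin{equation}\label{eq}
\Big(\frac{\partial^2}{\partial t^2}-\Delta\Big)u(t,z)=\sigma\big(u(t,z)\big)\dot F(t,z),\qquad u(0,z)=\frac{\partial u}{\partial t}(0,z)=0,
\end{equation}
where $z\in\R^d$, $u$ takes values in $\R^\nu$ with $\nu\in\{1,2\}$, and $\sigma$ is a bounded Lipschitz function with values in the $\nu\times\nu$ matrices. The components $F^1,\dots,F^\nu$ of the noise are independent centred Gaussian fields with covariance
\[
E\big(F^a(\varphi)F^a(\psi)\big)=\int ds\iint \varphi(s,z)\,|z-z'|^{-\beta}\,\psi(s,z')\,dz\,dz'.
\]

For $\beta\in\,]0,2\wedge d[$, the stochastic integral of Dalang and Mueller \cite{DM} gives a function-valued solution in any dimension. Dalang and Sanz-Sol\'e \cite{DS1} proved that such solutions have $\alpha$ spatial derivatives in $L^2$ for every $\alpha<1-\beta/2$. They pointed out that H\"older continuity would follow from the corresponding statement in $L^p$ for large $p$, and they carried out this programme for $d=3$ in \cite{DS2}; see also \cite{HHN}, and \cite{MS} for $d=2$. For $d\ge4$, Conus and Dalang \cite{CD} constructed a square integrable random field solution. They obtained moments of all orders and the H\"older exponents below $1-\beta/2$, but only for affine $\sigma$. To our knowledge, the non-affine case has remained open. The lack of $L^p$ estimates and of positivity of the fundamental solution is the main obstacle in later work on these dimensions \cite{SS,Eb}.

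We answer the question in the negative. Fix $\beta\in\,]0,1[$, $k\in\mathbb N$ and $T>0$, and let $d\ge d_0(\beta,k)$. In Theorem \ref{tscalar} we exhibit a scalar coefficient $\sigma$, as close to $1$ in $\mathcal C^k(\R)$ as we wish, such that for some finite $p$,
\begin{equation}\label{main}
u\notin L^p_{\rm loc}\big(]0,T[\times\R^d\big)\qquad\text{almost surely.}
\end{equation}
In particular, $u$ has no locally bounded modification and its $p$-th moments are not bounded on $[0,T]$. In Theorem \ref{tsystem} we obtain \eqref{main} for $\nu=2$ with a coefficient that is close to the identity matrix and has bounded derivatives of all orders. In that case $u$ is continuous inside a random backward light cone and tends to infinity at its vertex. We do not treat $\beta\in[1,2[$, nor scalar coefficients with bounded derivatives of all orders, and the dimension $d_0$ given by the proof is very large.

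The closest earlier result is deterministic. Tao \cite{Tao} constructed, for $d\ge11$, a system of two equations $\Box u=f(u)$, with all derivatives of $f$ bounded, and one spherically symmetric solution that blows up. We borrow from that paper the idea of a sequence of focusing waves, each generated by the previous one through the nonlinearity, and the use of a second component to keep the generations apart. There, the nonlinearity is fitted to the solution. Here, each wave is random at leading order, no symmetry survives, and the noise is rough at all scales. Any prescribed sequence of focal points has probability zero.

The mechanism is the following. When $u$ crosses a narrow bump of $\sigma$ at high speed, $\sigma(u)$ differs from a constant on a thin sheet in space-time, and the noise makes this sheet radiate. Suppose that the level sets of $u$ are spheres in $m$ of the coordinates, and let $B$ be the ratio of their radius to the thickness of the sheet. The radiation then converges on the axis of the spheres and is amplified by a factor $B^{m/2-2}$. With probability at least $B^{-d/40}$, the new wave reaches the next bump of $\sigma$ with level sets that are again spherical. When this happens, it does so in about $B^{d/20}$ nearly independent places, spread along the other $d-m$ coordinates. The resulting branching process is supercritical. Comparison with a branching process was used by Mueller \cite{Mu} to prove blow-up for heat equations with superlinear coefficients.

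In Section \ref{s2} we define $\sigma$ and an auxiliary equation in which the bumps act only on prescribed sheets. In Section \ref{s3} we prove that the rough part of its solution does not focus. The proof combines Gaussian concentration with regularity along vector fields that translate the low frequencies of the noise and leave the high ones in place. This is a probabilistic version of the striated regularity of Rauch and Reed \cite{RR}. Section \ref{s4} studies one Gaussian focusing wave, and Section \ref{s5} contains the results on Equation \eqref{eq}.

\section{The coefficient and a localised equation}\label{s2}

\subsection{The stochastic integral}

Throughout, $\beta\in\,]0,1[$ and time runs over $[0,1]$. Let $\mu(d\xi)=c|\xi|^{\beta-d}d\xi$ be the spectral measure and $G$ the fundamental solution, $\hat G(t)(\xi)=\sin(t|\xi|)/|\xi|$. For a predictable process $f$, set
\[
I[f](t)=\int_0^t\!\!\int_{\R^d}G(t-s,\cdot-z)f(s,z)\,F^1(ds,dz).
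\]
The isometry of \cite{DM} and Burkholder's inequality (see \cite{DS1}) give, for $p\ge2$,
\begin{equation}\label{iso}
E\|I[f](t)\|_{2}^p\le C_p\,E\Big(\int_0^t(t-s)^{2-\beta}\|f(s)\|_2^2\,ds\Big)^{p/2},
\end{equation}
where $\|\cdot\|_2$ is the norm of $L^2(\R^d)$. Since the wave propagator is a group on $L^2\times H^{-1}$, they also give
\begin{equation}\label{max}
E\sup_{s\le t}\big(\|I[f](s)\|_2+\|\partial_sI[f](s)\|_{H^{-1}}\big)^p\le C_p\int_0^tE\|f(s)\|_2^p\,ds.
\end{equation}
Both bounds hold for any homogeneous noise whose spectral measure is at most $\mu$. If that measure is carried by $\{|\xi|>R\}$, $R\ge1$, the right-hand side of \eqref{max} gains a factor $R^{-p/2}$.

Because $G(t)$ is supported in $\{|z|\le t\}$, the norms in \eqref{iso} may be taken over the sections of a backward light cone. This defines $I[f]$ for bounded $f$, and Picard iteration gives a unique locally square integrable solution of \eqref{eq}. It commutes with spatial translations of the noise. The random field of \cite{CD} is a version of this solution, since the two stochastic integrals reduce to the same Walsh integral when applied to a test function; see also \cite{DQ}.

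Let $P$ be a Fourier multiplier with smooth compactly supported symbol. Then $PI[f](t,z)$ is the terminal value of a martingale with quadratic variation
\begin{equation}\label{qv}
\int_0^tds\int\mu(d\eta)\,\big|\big\langle f(s),\,e^{\ii\eta\cdot}\,PG(t-s,z-\cdot)\big\rangle\big|^2 .
\end{equation}
By Plancherel's identity, the region $|\eta|>R$ contributes to \eqref{qv} at most
\begin{equation}\label{qvhigh}
CR^{\beta-d}\int_0^t\|f(s)\|_\infty^2\,\|PG(t-s)\|_2^2\,ds.
\end{equation}
We write $\cH$ for the Cameron--Martin space of $\dot F$, in which $\|g\|_\cH^2=c\iint|\xi|^{d-\beta}|\hat g(s,\xi)|^2\,d\xi\,ds$, and $(\cF_t)$ for the filtration of the noise.

\subsection{Scales and the coefficient}

Fix $k\ge1$ and set $\gamma=(1-\beta)/4$, $\kappa=\gamma/(100(k+1))$. We then choose, in this order, a large odd integer $m=2n+3$, a large dimension $d$, a small $\eps>0$ and a small $\ell_1>0$. Constants $C_m$ depend only on $\beta$, $k$ and $m$. Constants $C$, $c$ may also depend on $d$ and $\eps$, but never on $\ell_1$ or on the generation $j$. They are absorbed by positive powers of $\ell_j$ without comment. Define
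\[
B_j=\ell_j^{-4/m},\quad \theta_j=B_j^{-\kappa},\quad \Lambda_j=\frac{B_j}{\ell_j},\quad \ell_{j+1}=\frac{\theta_j}{\Lambda_j},\quad \rho_j=\theta_j^{1/10},\quad \tau_j=\ell_j^{\gamma}.
\]
Thus $B_{j+1}=B_j^{1+4(1+\kappa)/m}$. The sheet of generation $j$ will have radius $\ell_j$ and thickness $1/\Lambda_j$. The width of the $j$-th bump is $w_j=\ell_j^{3\kappa}$ if $\nu=1$, and $w_j=1$ if $\nu=2$. The amplitude $A_j$ of the $j$-th wave and the height $h_j$ of the bump are defined by
\begin{equation}\label{A}
A_j=w_{j+1}B_{j+1}\theta_j^{-2}=h_j\,\ell_j^{(3-\beta)/2}B_j^{n-1/2}H_j,\qquad H_j=C_*\sqrt{\log B_j},
\end{equation}
where $C_*$ is a constant of type $C_m$ fixed in Section \ref{s4}. For large $m$,
\begin{equation}\label{num}
h_j\le w_j\ell_j^{1/2},\qquad \tau_j\le w_jB_j^{-20},\qquad A_j\ge\theta_j^2w_jB_j,\qquad A_j\le\theta_jw_jB_j\ \text{ if }\nu=1 .
\end{equation}

Write $z=(x,y)\in\R^m\times\R^{d-m}$. Our model profile is the free wave
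\[
q(t,x)=1-|x|^2+200m(t+1)-m(t+1)^2=q_*-m(t-99)^2-|x|^2,\qquad q_*=10^4m+1.
\]
It vanishes on $\{t=-1,\ |x|=1\}$, a sphere whose inward light rays meet at the origin. Let $q_0=q(0,0)=199m+1$, and let $q_1=396m$ be the value of $q$ on $\{t=1,\ |x|=1\}$.

If $\nu=1$, let $e_j=1$. If $\nu=2$, let $e_j$ be the first basis vector for odd $j$ and the second for even $j$. Set
\[
a_1=-w_1B_1q(-2,0)\,e_1,\qquad a_{j+1}=a_j+w_jB_jq_0\,e_j+A_j(1-\theta_j^2q_*)\,e_{j+1}.
\]
Fix a smooth even function $\psi:\R\to[0,1]$ supported in $[-1,1]$ with $\psi=1$ near $0$, and let $\Psi(u)=\psi(|u|)$. The coefficient is given by $\sigma(u)\dot F=\dot F+\Sigma(u)\dot F^1$, where
\begin{equation}\label{sigma}
\Sigma(u)=\sum_{j\ge1}h_j\Psi\Big(\frac{u-a_j}{w_j}\Big)e_{j+1}+\mathbf 1_{\{\nu=1\}}\sum_{j\ge1}w_j^{k+1}\Psi\Big(\frac{u-a_j-w_jB_jq_1}{w_j}\Big).
\end{equation}
By \eqref{num}, the series converge in $\mathcal C^k$, and $\|\Sigma\|_{\mathcal C^k}\to0$ as $\ell_1\to0$. If $\nu=2$, all derivatives of $\Sigma$ are bounded. If $\nu=1$, then $\Sigma$ has compact support, and $a_\infty=\lim a_i$ satisfies $a_\infty\le a_j+w_jB_j(q_0+1)$. The terms of the second sum, which we call {\it side bumps}, are therefore supported to the right of $a_\infty$.

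\subsection{Cells and chains}

Let $s_1=3\ell_1$, $s_{j+1}=s_j-99\ell_{j+1}$ and $t_j=s_j-2\ell_j$. The times $t_j$ increase to a limit $t_\infty<3\ell_1$. A {\it frame} of generation $j$ is a centre $z_c$, with $|z_c|\le1-2^{-j}$, and a rotation $O_c$ of $\R^d$. It gives the {\it local coordinates} $(t,z)$ to the point $(s_j+\ell_jt,\ z_c+\ell_jO_cz)$. In local coordinates, let
\[
Q=[-2,4]\times\{|z|\le10\},\qquad \cL_a=\{(t,z)\in Q:\ |z|\le4+a,\ |B_jq|\le3+a\}\quad(a=0,1,2),
\]
and let $\cK$ be the solid backward light cone with vertex $(4,0)$. The sheets $\cL_a$ lie in $\{|t+1|\le1/2\}$, hence between the times $t_j$ and $t_{j+1}$. On $Q$ we have
\begin{equation}\label{spacelike}
\partial_tq\ge190m,\qquad|\nabla_xq|\le20,
\end{equation}
so these sheets are spacelike. Let $\chi=\chi_0(z)\chi_1(B_jq)\mathbf 1_Q$ be a smooth cut-off with values in $[0,1]$ and $\chi_0$ radial, which is supported in $\cL_0$ and equals $1$ where $|z|\le3$ and $|B_jq|\le2$.

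A {\it cell} $c$ of generation $j$ is a frame together with an $\R^\nu$-valued polynomial $\pi_c(t,z)$ of degree at most $r=\lceil m(d+1)/\kappa\rceil$ such that
\begin{equation}\label{pi}
|\pi_c|\le\rho_j,\qquad|\pi_c\cdot e_j|\le\rho_j^2\qquad\text{on }Q.
\end{equation}
Frames and polynomials are taken from fixed $\ell_j^2$-nets of cardinality at most $\ell_j^{-C}$, and the polynomial $0$ is allowed. We write $Q(c)$, $\cL_a(c)$, $\cK(c)$ for the above sets in the frame of $c$, and put
\[
\phi_c=a_j+w_j(B_jq\,e_j+\pi_c),\qquad f_c(u)=h_j\,\chi\,\Psi\Big(\frac{u-a_j}{w_j}\Big),\qquad X_c=I[f_c(\phi_c)].
\]
The field $X_c$ is Gaussian and depends only on the noise in $\cL_0(c)$. A family of cells or frames of generation $j$ is {\it spread} if it has at least $B_j^{d/20}$ members and their centres are at mutual distances at least $\ell_jB_j^{1/20}$.

To start the cascade, use the frame $(0,{\rm Id})$ of generation $1$. Let $\cC_1$ be the spread family of its translates by $(0,y)$, $y\in B_1^{1/2}\mathbb Z^{d-m}$, $|y|\le B_1$, with $\pi_c=0$; we add these frames to the net. Let $\zeta$ be $a_1+w_1B_1qe_1$ multiplied by a smooth cut-off with values in $[0,1]$, which equals $1$ on $[-2,4]\times\{|x|\le10,\ |y|\le2B_1\}$ and vanishes at distance $1/2$ from this set. In the original coordinates, $|\partial^a\zeta|\le C_aB_1\ell_1^{-|a|}$.

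A {\it chain} of length $j$ is any sequence $(c_1,\dots,c_j)$ of cells of generations $1,\dots,j$. There are at most $\ell_j^{-C}$ of them. Given a chain, we write $\phi_i$, $f_i$ for $\phi_{c_i}$, $f_{c_i}$. Let $Z$ be the solution of \eqref{eq} with $\sigma={\rm Id}$. The {\it localised equation} is
\begin{equation}\label{loc}
v^j=\zeta+Z+\sum_{i\le j}Y_i\,e_{i+1},\qquad Y_i=I[f_i(v^j)].
\end{equation}
The $f_i$ act during disjoint time intervals. Hence the coefficient of \eqref{loc} is bounded and Lipschitz uniformly in the chain, and the whole field $Y_i$ is $\cF_{t_{i+1}}$-measurable and depends only on $c_1,\dots,c_i$. We set $v^0=\zeta+Z$. We say that the chain is {\it tuned} if
\[
|v^{i-1}-\phi_i|\le\tau_i\ \text{ on }Q(c_i)\quad(i\le j),\qquad |Y_i|\le\tau_i\ \text{ on }\cL_2(c_i)\quad(i<j).
\]

\section{Absence of focusing at high frequencies}\label{s3}

Let $K$ be a large parameter. A quantity is {\it negligible} if it is $O(K^{-M})$ for every $M$, and an event holds {\it with overwhelming probability} (w.o.p.) if its complement has negligible probability. Suppose that a random field has $L^p(\Omega)$ norms at most $C_pb$ for all $p$, and that $1/b$, the size of its domain and (w.o.p.) its Lipschitz constant are bounded by powers of $K$. A union bound over a grid then shows that its supremum is at most $K^\eps b$ w.o.p. We use this without further mention. For band-limited stochastic integrals, the Lipschitz bound in $(t,z)$ comes from \eqref{max}.

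Fix a smooth radial function $\vartheta:\R^d\to[0,1]$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $S_N$ be the multiplier $\vartheta(\xi/N)$. The aim of this section is the following result.

\begin{theorem}\label{t1}
With overwhelming probability in $1/\ell_j$, for every tuned chain of length $j$, the field $Y_j$ is continuous and
\begin{enumerate}
\item[\rm(i)] $|Y_j|\le\tau_j$ on $\cL_2(c_j)$;
\item[\rm(ii)] $|Y_j-X_{c_j}|\le A_jB_j^{-3}$ on $[0,1]\times\R^d$;
\item[\rm(iii)] $\sum_{i\le j}|(1-S_N)Y_i|\le\ell_j^{2\gamma}$ on $[0,1]\times\R^d$, for $N=\Lambda_j\theta_j^{-1/2}$.
\end{enumerate}
\end{theorem}

Since there are at most $\ell_j^{-C}$ chains, we may fix one for the rest of the section. We need three preliminary results. The first says that linear functionals of the solution hardly depend on the high frequencies of the noise.

\begin{prop}\label{pconc}
Let $1\le K\le K'$. Let $V$ solve \eqref{loc} with the noise restricted to the frequencies $|\xi|\le K'$, and let $E_K$ be the conditional expectation given the frequencies $|\xi|\le K$. Then, for $p\ge2$,
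\begin{align}
\big\|\langle V(t)-E_KV(t),\varphi\rangle\big\|_{L^p(\Omega)}&\le C_pK^{(\beta-d)/2}\|\varphi\|_{H^{-1/2}},\label{conc1}\\
\big\|\langle f_i(V(t))-E_Kf_i(V(t)),\varphi\rangle\big\|_{L^p(\Omega)}&\le C_p\frac{h_i}{w_i}\,\ell_i^{1/2}K^{(\beta-d)/2}\|\varphi\|_2.\label{conc2}
\end{align}
\end{prop}

\begin{proof}
Differentiating the Picard iterations shows, as usual, that $V$ is Malliavin differentiable. Its derivative $J(t)g$ in the direction $g$ solves
\[
J(t)g=\int_0^tG(t-s)*(\sigma_sg(s))\,ds+I[b\,Jg](t).
\]
Here $\sigma_s$ and $b$ are bounded predictable matrices, $b$ is supported in $\{|z|\le2\}$, and $I$ refers to the restricted noise. We claim that the norm of $J(t)$, as an operator from $L^2([0,1]\times\R^d)$ to $H^{1/2}$, has bounded moments of all orders. The first term is bounded deterministically.

Let $W$ be a Gaussian field on $\R^d$ with spectral measure at most $\mu$, and let $b$ be deterministic for the moment. Since the Riesz kernel is positive, the Littlewood--Paley piece of $bW$ at frequency $N$ has pointwise variance at most $CN^\beta$, and it decays rapidly outside $\{|z|\le3\}$. Choose $\beta/2<a<a'<1/2$, which is possible because $\beta<1$. Then the norm of $bW$ in the Besov space $B^{-a}_{\infty,\infty}$ has bounded moments. Multiplication by an element of this space maps $H^{1/2}$ to $H^{-a'}$ \cite[Section 2.8]{BCD}. On distributions supported in a fixed ball, the embedding $H^{-a'}\subset H^{-1/2}$ belongs to the Schatten class $\mathfrak S^p$ for $p>d/(1/2-a')$. Finally, $G(t)*$ maps $H^{-1/2}$ to $H^{1/2}$. Thus $\varphi\mapsto G(t)*(bW\varphi)$ has bounded second moment in $\mathfrak S^p(H^{1/2})$.

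For $p\ge2$, $\mathfrak S^p$ is $2$-uniformly smooth \cite{BCL}, so Burkholder's inequality holds for $\mathfrak S^p$-valued stochastic integrals \cite{Br}. By the ideal property, the operator $g\mapsto I[bJg](t)$ has $p$-th moment in $\mathfrak S^p$ at most $C\int_0^tE\|J(s)\|^p\,ds$. Iteration proves the claim.

If $g$ has spatial frequencies $|\xi|>K$, then $\|g\|_{L^2}\le CK^{(\beta-d)/2}\|g\|_\cH$. Now apply the Gaussian Poincar\'e inequality $\|\Phi-E\Phi\|_{L^p}\le C_p\|\,\|D\Phi\|_\cH\|_{L^p}$ \cite{Pi} to these frequencies, conditionally on the others. This gives \eqref{conc1}. For \eqref{conc2}, use also $|\partial_uf_i|\le Ch_i/w_i$ and the fact that, by Sobolev's inequality, the $L^2$ norm on a ball of radius $4\ell_i$ is at most $C\ell_i^{1/2}$ times the $H^{1/2}$ norm.
\end{proof}

The second result says that a spacelike sheet does not feel its own radiation.

\begin{prop}\label{plocal}
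Let $K=1/\ell_j$, $N_0=K^{1+2\eps}$ and $N_1=\Lambda_jK^{2\eps}$. Let $f$ be predictable, bounded by $1$ and supported in $\cL_0(c_j)$, and let the noise have spectral measure at most $\mu$. Then, at points of $\cL_2(c_j)$, both $S_{N_0}I[f]$ and $S_{N_1}I[f]$ have $L^p(\Omega)$ norm at most $C_p\ell_j$.
\end{prop}

\begin{proof}
If $f$ is supported in a space-time set of diameter $\varrho$, then \eqref{iso} and Bernstein's inequality bound the $L^p(\Omega)$ norm of $S_NI[f](t,z)$ by $C_p\varrho^{(3-\beta)/2}(\varrho N)^{d/2}$. For $N_0$, take $\varrho=C\ell_j$. The kernel $S_{N_1}G(t-s,z-z')$ is negligible unless $|z-z'|\le t-s+1/\Lambda_j$. If $(t,z)\in\cL_2$ and $(s,z')\in\cL_0$, this inequality and \eqref{spacelike} force $t-s\le C/\Lambda_j$. For $N_1$ we may therefore take $\varrho=C/\Lambda_j$. In both cases the bound is at most $C_p\ell_j^{(3-\beta)/2}K^{d\eps}$.
\end{proof}

The third result passes from frequency $K$ to frequency $K^2$. Let $C_1$ be four times the $L^1$ norm of the kernel of $S_1$.

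\begin{prop}\label{pwindow}
Let $K=1/\ell_j$ or $K\ge1/\ell_j^2$. Set $N_0=K^{1+2\eps}$, and fix $N$ with $\max(N_0,\Lambda_jK^{2\eps})\le N\le N_0^2$. With overwhelming probability in $K$, the condition
\begin{equation}\label{HK}
|S_{N_0}v^j-\phi_i|\le C_1\tau_i\quad\text{on }\cL_1(c_i),\text{ for all }i\le j,
\end{equation}
implies that $|(S_{N_0^2}-S_N)Y_i|\le N^{-3\gamma}$ for all $i\le j$. If $K=1/\ell_j$, it also implies that $|S_{N_0^2}(Y_j-X_{c_j})|\le A_jB_j^{-4}$.
\end{prop}

\begin{proof}
We embed the equation in a family of equations with the same law.

\step1 Let $K_l=K^{1+l\eps}$ for $0\le l\le L=\lceil4d/\eps\rceil$, and $\TT=(\R^d/2\pi\mathbb Z^d)^L$. Let $[\xi]$ be the point of $\mathbb Z^d$ nearest to $\xi$. For $\alpha\in\TT$, define $F^\alpha$ by multiplying the spatial Fourier transform of $F$ by
\[
1\ \text{ if }|\xi|\le K_0,\qquad e^{\ii\alpha_l\cdot[\xi]}\ \text{ if }K_{l-1}<|\xi|\le K_l,\qquad 0\ \text{ if }|\xi|>K_L.
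\]
These noises are real, smooth in $(z,\alpha)$, and all have the same law. Let $V^\alpha$, $Z^\alpha$, $I^\alpha$ be the analogues of $v^j$, $Z$, $I$ for $F^\alpha$. By \eqref{max} and Gronwall's lemma, replacing $F$ by $F^0$ changes $Y_i$ and $X_{c_j}$ by $O(K^{-2d})$ in $L^p(\Omega;L^\infty_tL^2_z)$. By Bernstein's inequality, their frequencies below $2N_0^2$ change by at most $K^{-d/2}$ uniformly, w.o.p. It is therefore enough to prove the conclusions, with a small gain, for $F^0$.

For large $M$, the equation for $V^\alpha-\zeta-Z^\alpha$ has locally Lipschitz coefficients in $H^M(\R^d\times\TT)$, so it has a continuous solution in this space up to an explosion time. Let $\st\le1$ be the first time at which $|V^\alpha-\phi_i|\ge2C_1\tau_i$ at a point of $\cL_1(c_i)$, for some $i$ and some $\alpha$. Set
\[
f_i^\alpha=\mathbf 1_{\{t\le\st\}}f_i(V^\alpha),\qquad Y_i^\alpha=I^\alpha[f_i^\alpha].
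\]

\step2 For $0\le l\le L$ and a unit vector $\omega\in\R^d$, consider the constant vector field
\[
D=\omega\cdot\Big(\nabla_z-\sum_{l'>l}\nabla_{\alpha_{l'}}\Big).
\]
It commutes with convolution by $G$. On $F^\alpha$ it acts as the multiplier $\ii\omega\cdot\xi$ for $|\xi|\le K_l$, and as $\ii\omega\cdot(\xi-[\xi])$ for $|\xi|>K_l$. Hence $D^aF^\alpha$ has spectral measure at most $K_l^{2a}\mu$.

Fix $i\le j$. Let $\lambda=K_l$ if $\omega$ is a $y$-direction of the frame of $c_i$, and $\lambda=\max(K_l,\Lambda_i)$ otherwise. We claim that for all large $M$ and all $p$,
\begin{equation}\label{stri}
\Big\|\sup_t\big(\|D^Mf_i^\alpha(t)\|_{L^2(\R^d\times\TT)}+\|D^MY_i^\alpha(t)\|_{L^2(\R^d\times\TT)}\big)\Big\|_{L^p(\Omega)}\le C_{M,p}\,K\lambda^M .
\end{equation}
Indeed, for $i'\le i$ and $t\le\st$ we can write
\[
f^\alpha_{i'}=h_{i'}\,\chi\,\Psi(B_{i'}qe_{i'}+\pi_{c_{i'}}+U),\qquad U=(V^\alpha-\phi_{i'})/w_{i'},
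\]
and $|U|\le1$ on $\cL_1(c_{i'})$. Since $\Lambda_{i'}\le1/\ell_j\le K$ for $i'<j$, the derivatives $D^a$, $a\ge1$, of $\chi$, $B_{i'}q$ and $\pi_{c_{i'}}$ are $O(\lambda^a)$. Moreover, a segment $\Gamma$ of an orbit of $D$, of parameter length $c/\lambda$, stays in $\cL_1(c_{i'})$ if it meets $\cL_0(c_{i'})$. The one-dimensional Gagliardo--Nirenberg inequalities (Moser's composition estimate) give, for $M>r$,
\[
\sum_{a\le M}\lambda^{-a}\|D^af^\alpha_{i'}\|_{L^2(\Gamma)}\le C_M\big(|\Gamma|^{1/2}+\lambda^{-M}\|D^MV^\alpha\|_{L^2(\Gamma)}\big).
\]
Here we used $h_{i'}\le w_{i'}$ and $D^M\phi_{i'}=0$. Averaging the square of this inequality over the segments, we may replace $\Gamma$ by $\{|z|\le2\}\times\TT$. Now apply Leibniz's rule to $D^M(f_{i'}^\alpha\dot F^\alpha)$, and \eqref{max} to each term. The contributions of $\zeta$ and $Z^\alpha$ to $D^MV^\alpha$ are $O(K\lambda^M)$, and Gronwall's lemma gives \eqref{stri}.

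Finitely many of the fields $D$ form a basis of the constant vector fields on $\R^d\times\TT$. Therefore, uniformly in $t$ and in every $L^p(\Omega)$,
\begin{equation}\label{crude}
\|f_i^\alpha\|_{H^M(\R^d\times\TT)}+\|Y_i^\alpha\|_{H^M(\R^d\times\TT)}+\|\partial_tY_i^\alpha\|_{H^{M-1}(\R^d\times\TT)}=O(KK_L^M).
\end{equation}
These estimates hold uniformly along a sequence of stopping times announcing the explosion, so there is no explosion up to and including time $\st$. The bound \eqref{crude} also supplies the Lipschitz constants in $\alpha$ needed for union bounds, and shows that $(1-S_{K_L^2})Y_i^\alpha$ is negligible.

\step3 For $N\in[N_0,K_L^2]$, let $\bar N=\max(N,\Lambda_iK^{2\eps})$. In the frame of $c_i$, let $S^i_N$ be the multiplier $\vartheta(\xi_x/\bar N,\xi_y/N)$ and $\mathcal E_N$ the ellipsoid $|(\xi_x/\bar N,\xi_y/N)|\le1/2$. Note that $S_N^i=S_N$, except when $i=j$, $K=1/\ell_j$ and $N<\Lambda_jK^{2\eps}$. Let $l\le L$ be the largest index with $K^\eps K_l\le N$, and let $\Pi$ denote the average over $(\alpha_{l'})_{l'>l}$.

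We have $\omega\cdot\nabla_z\Pi=\Pi D$. If $\xi\notin\mathcal E_N$, then $|\omega\cdot\xi|\ge cK^\eps\lambda$ for one of the coordinate directions $\omega$, with $\lambda$ as in Step 2. By \eqref{stri}, the part of $\Pi f_i^\alpha$ with frequencies outside $\mathcal E_N$ is negligible in $L^2(\R^d\times\TT)$. By interpolation with \eqref{crude}, it is negligible in $L^2(\R^d)$ uniformly in $\alpha$.

On the other hand, $E_{K_l}f_i(V^\alpha)$ does not depend on $(\alpha_{l'})_{l'>l}$. So \eqref{conc2} applies to $f_i^\alpha-\Pi f_i^\alpha$. This difference vanishes if $l=L$, and $K_l\ge NK^{-2\eps}$ otherwise. Consequently, if $\hat\varphi$ vanishes on $\mathcal E_N$,
\begin{equation}\label{nofocus}
\|\langle f_i^\alpha(s),\varphi\rangle\|_{L^p(\Omega)}\le C_pK^{d\eps}\,\frac{h_i}{w_i}\,\ell_i^{1/2}N^{(\beta-d)/2}\|\varphi\|_2 .
\end{equation}

Let $P=S^i_{N'}-S_N^i$ with $N\le N'\le2N$. Then $\|PG(t)\|_2\le CN^{(d-m)/2}\bar N^{m/2-1}$. In \eqref{qv}, use \eqref{nofocus} for $|\eta|\le N/2$, a region of $\mu$-measure $CN^\beta$, and \eqref{qvhigh} for $|\eta|>N/2$. When $\bar N=N$, this bounds $PY_i^\alpha$ by $C_pK^{d\eps}N^{\beta-1}$ in $L^p(\Omega)$. Since $\beta-1=-4\gamma$, summing over dyadic scales gives, w.o.p.,
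\begin{equation}\label{high}
\sup_{t,z,\alpha}|(1-S_N)Y_i^\alpha|\le K^{2d\eps}N^{-4\gamma}\qquad\text{if }\bar N=N .
\end{equation}

Now let $i=j$ and $K=1/\ell_j$, and drop the index $j$ from the scales. The process $\tilde f=f_j^0-\mathbf 1_{\{t\le\st\}}f_j(\phi_j)$ is bounded by $Ch\tau/w$. It satisfies \eqref{nofocus}, because the frequencies of $f_j(\phi_j)$ outside $\mathcal E_N$ are negligible. It lives during a time $C\ell$. The same computation bounds $PI^0[\tilde f]$ by
\[
C_pK^{d\eps}\,\frac hw\,\ell^{1/2}\big(\ell^{1/2}N^\beta+\tau N^{\beta/2}\big)N^{-1}(\bar N/N)^{m/2-1}.
\]
We have $N\ge1/\ell$, $\bar N/N\le B$ and $\ell^{(1-\beta)/2}\le\tau$. Hence the sum over dyadic $N\ge N_0$ is at most $C_pK^{d\eps}h\ell^{(3-\beta)/2}B^{m/2}\tau/w$. By \eqref{iso} and Bernstein's inequality, $S_{N_0}^jI^0[\tilde f]$ obeys the same bound. By \eqref{A} and \eqref{num}, we obtain w.o.p.
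\begin{equation}\label{gauss}
|S_{N_0^2}I^0[\tilde f]|\le K^{2d\eps}AB^2\tau/w\le AB^{-5}.
\end{equation}

\step4 It remains to show that \eqref{HK} implies $\st=1$ w.o.p. On $\cL_1(c_i)$, for $t\le\st$, write
\[
V^\alpha-\phi_i=(S_{N_0}v^j-\phi_i)+S_{N_0}(V^0-v^j)+S_{N_0}(V^\alpha-V^0)+(1-S_{N_0})V^\alpha .
\]
The second term was estimated in Step 1. Since $E_KV^\alpha=E_KV^0$, \eqref{conc1} bounds the third by $K^{(\beta-1)/2+2d\eps}=K^{-2\gamma+2d\eps}$. In the fourth, $\zeta$ is negligible and the Gaussian field $Z^\alpha$ contributes at most $K^{-1/2}$. The fields $Y^\alpha_{i'}$ are covered by \eqref{high}, except for $Y_j^\alpha$ when $K=1/\ell_j$. That field vanishes on the earlier sheets. On $\cL_1(c_j)$ we write $1-S_{N_0}=(1-S_{N_1})+S_{N_1}-S_{N_0}$ and use \eqref{high} and Proposition \ref{plocal}.

The last three terms therefore add up to at most $K^{-3\gamma/2}<\tau_i$. Under \eqref{HK} the threshold $2C_1\tau_i$ is not reached, so $\st=1$. Then \eqref{high} and \eqref{gauss} give the conclusions.
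\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
We apply Proposition \ref{pwindow} successively with $K=\ell_j^{-2^a}$, $a=0,1,\dots$. The exceptional probabilities are summable, and the frequency $N_0^2$ of one step is the frequency $N_0$ of the next.

Let us check \eqref{HK}. The operator $S_{N_0}$ preserves polynomials, and its kernel is negligible at distances larger than $c/K$. For $i<j$ we have $\Lambda_i\le K$ and $|v^j-\phi_i|\le2\tau_i$ on $\cL_2(c_i)$, which gives \eqref{HK} for this $i$. In the same way, $|S_{N_0}v^{j-1}-\phi_j|\le C_1\tau_j/2$ on $\cL_1(c_j)$. Finally, $|S_{N_0}Y_j|\le\tau_j$ on $\cL_2(c_j)$. For $a=0$ this follows from Proposition \ref{plocal}. For $a\ge1$ it follows from the bound on $S_{N_1}Y_j$ in that proposition and from the conclusions of the previous steps.

It follows that $S_{N_0}Y_i$ converges uniformly as $a\to\infty$, which gives continuity, (i) and (iii). It also gives $|(1-S_N)Y_j|\le C\ell_j^{6\gamma}$ for $N=\ell_j^{-2-4\eps}$. By \eqref{qvhigh} and the smoothness of $f_j(\phi_j)$, we have $|(1-S_N)X_{c_j}|\le\ell_j^{1/2}$ w.o.p. Both bounds are smaller than $A_jB_j^{-4}$, and (ii) follows.
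\end{proof}

\section{Focusing of the Gaussian stochastic integral}\label{s4}

In this section $c$ is a cell of generation $j$. We drop the index $j$ from the scales, use a prime for the index $j+1$, and work in the local coordinates of $c$. Set $R=B^{20/m}$. We take $m$ so large that $R^{20}\le1/\rho$.

Let $W_c=\phi_c+X_ce_{j+1}$. We say that $c$ is {\it fertile} if
\begin{equation}\label{F1}
|X_c|\le AR^3(|q|+1/B)\quad\text{on }Q(c),
\end{equation}
and if there is a spread family of frames $c'$ of generation $j+1$, with centres in $\{|z|\le2B^{-3/4}\}$, each of which satisfies
\begin{align}
\big|(W_c-a_{j+1})\cdot e_{j+1}-w'B'q(t',x')\big|&\le w'\rho'^3&&\text{on }Q(c'),\label{F2}\\
(W_c-a_{j+1})\cdot e_{j+1}&\le-3w'&&\text{on }\cK(c')\text{ between the times }t_j\text{ and }t_{j+1}.\label{F3}
\end{align}
Here $(t',x',y')$ are the local coordinates of $c'$.

\begin{theorem}\label{t2}
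A given spread family of cells of generation $j$ contains a fertile cell with probability at least $1-B_j^{-\beta/40}$.
\end{theorem}

\subsection{The shape of the wave}

By scaling and \eqref{A}, $X_c=AH^{-1}\X$, where
\[
\X=B^{1/2-n}I[f],\qquad f=\chi\,\Psi(Bqe_j+\pi_c),
\]
and $I$ now refers to the rescaled noise, which has the same law as $F^1$. Write $\X=\X^{\rm lo}+\X^{\rm hi}$, according to whether the frequency of the noise satisfies $|\eta|\le R$ or $|\eta|>R$. Let $(\bar t,\bar x)=(Bt,Bx)$, and let $\bar\partial$ denote derivatives in these variables. We write ${\rm sd}$ for the standard deviation and $d\omega$ for the uniform probability on the unit sphere of $\R^m$.

\begin{prop}\label{pshape}
The following statements hold uniformly in the cell $c$.
\begin{enumerate}
\item[\rm(a)] $E\sup|\X^{\rm hi}|\le B^{-8}$.
\item[\rm(b)] On $Q$, ${\rm sd}(\X^{\rm lo})\le\min\big(C_m,\ CR(|q|+1/B)\big)$ and ${\rm sd}(\bar\partial\X^{\rm lo})+{\rm sd}(\partial_y\X^{\rm lo})\le C$. For $t\ge-1/2$ and all multi-indices, ${\rm sd}(\bar\partial^a\X^{\rm lo})\le C_a$ and ${\rm sd}(\bar\partial^a\partial_y^b\X^{\rm lo})\le C_{a,b}R^{1+|b|}$.
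\item[\rm(c)] Let $g\in\mathcal C_0^\infty(\R)$ and $\Upsilon\in\mathcal S(\R^d)$. Adding $B^{1/2}g(B(s+1))\Upsilon(z)$ to the noise adds a deterministic function to $\X^{\rm lo}$. As $B\to\infty$, this function converges, locally uniformly in $(\bar t,\bar x,y)$ with all its derivatives, to
\begin{equation}\label{resp}
\int\Gamma_g(\bar t+\omega\cdot\bar x)\,(\chi_0\Upsilon)(\omega,y)\,d\omega,\qquad \Gamma_g(\varrho)=c_m'\int\psi^{(n)}\big((200m+2)s-2\varrho\big)g(s)\,ds,
\end{equation}
where $c'_m\ne0$. On $Q$ it is bounded by $C(1+|(\bar t,\bar x)|)^{-1}+o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Decompose $\X^{\rm hi}$ dyadically with the multipliers $\vartheta(\xi_x/\bar N,\xi_y/N)$, where $N\ge R$ and now $\bar N=\max(N,B^{1+1/m^2})$. Each $x$-derivative of $f$ costs a factor $B$ and each $y$-derivative costs a constant. Thus the region $R<|\eta|\le N/2$ contributes $O(N^{-M})$ to \eqref{qv}, for every $M$. By \eqref{qvhigh}, the piece at scale $N$ has standard deviation at most $CB^{2-m/2}N^{(\beta-m)/2}\bar N^{m/2-1}$. These bounds decrease geometrically from $B^{-9+O(1/m)}$, and taking suprema costs a factor $C\sqrt{\log(BN)}$.

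(b) Let $M_t\varphi(x,y)=\int\varphi(x+t\omega,y)\,d\omega$. By Kirchhoff's formula, the fundamental solution in $\R^m$ acts on $\varphi$ as $c_m\Phi^{(n)}(t^2/2)$, where $\Phi(t^2/2)=t^{m-2}M_t\varphi$. We also have the classical identity
\[
\frac{\sin(t|\xi|)}{|\xi|}=\int_0^tJ_0\big(|\xi_y|\sqrt{t^2-s^2}\big)\cos(s|\xi_x|)\,ds .
\]
The function $\mathsf j(a)=J_0(\sqrt{2a})$ has bounded derivatives on $[0,\infty[$. Integrating by parts $n+1$ times in the variable $s^2/2$, we get
\begin{align*}
c_m^{-1}G(t)*\varphi={}&\sum_{a=0}^n\mathsf j^{(a)}(0)(-\Delta_y)^a(t^{-1}\partial_t)^{n-a}\big(t^{m-2}M_t\varphi\big)\\
&+(-\Delta_y)^{n+1}\int_0^{t^2/2}\mathsf j^{(n+1)}\big((s-t^2/2)\Delta_y\big)\Phi(s)\,ds .
\end{align*}
Apply this to $\varphi=f(s)e^{\ii\eta\cdot}$ with $|\eta|\le R$. Taking the Fourier transform in $y$, we see that the last term is $O(R^{2n+2})=O(B^{20})$. With $z_\omega=(x+(t-s)\omega,y)$, we obtain
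\begin{equation}\label{kir}
B^{-n}G(t-s)*\big(f(s)e^{\ii\eta\cdot}\big)(z)=\int(\kk_0+\kk_1)\,e^{\ii\eta\cdot z_\omega}\,d\omega+\kk_2,
\end{equation}
where
\[
\kk_0=c_m(t-s)^{n+1}\big[\chi\,(\omega\cdot\nabla_xq)^n\,\psi^{(n)}(Bq)\big](s,z_\omega).
\]
The kernels $\kk_0$ and $\kk_1$ vanish unless $(s,z_\omega)\in\cL_0$, and both are $O(t-s)$. The kernel $\kk_1$ collects the effect of $\pi_c$ and the terms of relative size $O(R^2/B)$. Hence $\kk_0=O(1)$ and $\kk_1=O(\rho)$, together with their derivatives $\bar\partial^a\partial_y^b$. Finally, $\bar\partial^a\partial_y^b\kk_2=O(B^{-10}R^{|b|})$.

By \eqref{spacelike}, for each $\omega$ the set of $s$ such that $(s,z_\omega)\in\cL_0$ has length at most $C_m/B$, and on this set $t-s\le C(|q(t,x)|+1/B)$. Also, $\mu\{|\eta|\le R\}=CR^\beta$. This proves the bounds in (b) that contain $R$. It also shows that $\kk_1$ and $\kk_2$ contribute $o(1)$ to the other bounds, as do the terms in which $\bar\partial$ falls on $e^{\ii\eta\cdot z_\omega}$.

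The kernel $\kk_0$ does not depend on $\eta$, so for this kernel we may extend the $\eta$-integral to $\R^d$. Its variance is then at most
\[
B\int ds\iint\frac{|\kk_0(\omega)|\,|\kk_0(\omega')|}{((t-s)|\omega-\omega'|)^{\beta}}\,d\omega\,d\omega'\le C_m .
\]
This constant does not depend on $d$. The same computation applies to the derivatives of $\kk_0$. A derivative $\partial_y$ falling on the exponential replaces $\beta$ by $\beta+2<m-1$, and the integral remains finite.

(c) Integrate \eqref{kir} against $\hat\Upsilon(\eta)$ and $Bg(B(s+1))$. The kernels $\kk_1$, $\kk_2$ and the restriction to $|\eta|\le R$ contribute $o(1)$. If $s=-1+\bar s/B$, then
\[
Bq(s,z_\omega)\to(200m+2)\bar s-2(\bar t+\omega\cdot\bar x),\qquad\omega\cdot\nabla_xq(s,z_\omega)\to-2,
\]
which gives \eqref{resp}. For the last statement, note that $\kk_0$ contributes only when $\big||x+(t-s)\omega|-1\big|\le C/B$. These $\omega$ have measure at most $C/((t-s)|\bar x|)$, and there are none if $|\bar t|>|\bar x|+C$.
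\end{proof}

\subsection{The probability of reproduction}

\begin{prop}\label{pfert}
Every cell of generation $j$ is fertile with probability at least $B_j^{-d/40}$.
\end{prop}

\begin{proof}
Set
\[
\Xi=b+H^{-1}\X^{\rm lo},\qquad b=\frac wA\big(B(q-q_0)e_j+\pi_c\big)\cdot e_{j+1}.
\]
By the definition of $a_{j+1}$,
\begin{equation}\label{Xi}
(W_c-a_{j+1})\cdot e_{j+1}=A\big(\Xi-1+\theta^2q_*+H^{-1}\X^{\rm hi}\big).
\end{equation}
On bounded sets of $(\bar t,\bar x,y)$, the function $b$ and its derivatives are $O(B^{-1/2})$. For $t\le0$ we have $q\le q_0$, hence $b\le B^{-1/2}$. We want $\Xi$ to be close to $\mathsf P=1-m\bar t^{\,2}-|\bar x|^2$ near the origin.

Let $k_0=\lceil2/\kappa\rceil$. Let $\cJ$ be the list of derivatives $\partial_{\bar t}^{a_0}\partial_{\bar x}^a$ at the origin with $a_0\le1$ and $a_0+|a|\le k_0$. Their number $n_0$ does not depend on $d$. Let $\cJ'$ be the list of the $2(d-m)$ derivatives $\partial_{y_i}$, $\partial_{y_i}\partial_{\bar t}$ at the origin.

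\step1 We construct a shift of the noise. The functions $\Gamma_g$ are dense in the space of functions that vanish at infinity with their first $k_0$ derivatives. Indeed, a functional annihilating them has a continuous Fourier transform, which must vanish outside the discrete zero set of $\xi^n\hat\psi(\xi/2)$. We can therefore choose $g$, independently of $d$, such that $\Gamma_g(\varrho)=1-m\varrho^2+O(|\varrho|^{k_0+1})$ and $\Gamma_g(\varrho)<1$ for $\varrho\ne0$. The function
\[
\Theta(\bar t,\bar x)=\int\Gamma_g(\bar t+\omega\cdot\bar x)\,d\omega
\]
has $\mathsf P$ as its Taylor polynomial of order $k_0$. It is less than $1$ away from the origin and tends to $0$ at infinity.

Let $\Upsilon_0(z)$ be the multiple of $\int_1^2e^{-a|z|^2}a^{\beta/2-1}da$ that equals $1$ for $|z|=1$. The same integral over $]0,\infty[$ is $|z|^{-\beta}$ times a constant depending only on $\beta$. Hence $\Upsilon_0$ is the Fourier transform of a measure $\mu_0\le C_m\mu$, and its squared Cameron--Martin norm is
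\[
\int\Big(\frac{d\mu_0}{d\mu}\Big)^2d\mu\le C_m\Upsilon_0(0)\le C_m .
\]
For the pair $(g,\Upsilon_0)$, the limit \eqref{resp} is $\Theta$ times a function of $|y|$ with values in $[0,1]$, equal to $1$ at $y=0$.

Next, $(\cJ,\cJ')$ maps the span of the limits \eqref{resp} onto $\R^{n_0+2(d-m)}$. To see this, first take $\Upsilon$ independent of $y$ near the unit sphere. Then $\cJ'=0$, and we can approximate the jets of all the functions $(\bar t+\omega\cdot\bar x)^a$. Using both $\omega$ and $-\omega$, and the fact that powers of linear forms span the polynomials, we obtain all values of $\cJ$. Taking instead $\Upsilon=y_i$ near the sphere, we obtain $\cJ=0$ and all values of $\cJ'$.

We may thus correct the shift given by $(g,\Upsilon_0)$ by a shift of norm $o(1)$ and multiply the result by $H$. We obtain a shift of norm at most $C_mH$, which adds to $H^{-1}\X^{\rm lo}$ a function $\Theta_B$ such that
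\[
\cJ(b+\Theta_B)=\cJ(\mathsf P),\qquad\cJ'(b+\Theta_B)=0 .
\]
Recall that a shift changes a Gaussian variable by at most its norm times the standard deviation. In particular, the correction changes $\Theta_B$ by $o(1)$ uniformly on $Q$.

Fix $\varrho_0\in\,]0,1[$, small in terms of $m$ and $\|\Theta\|_{\mathcal C^3}$. By Proposition \ref{pshape}(c), there is $\delta_0>0$, independent of $d$, such that for large $B$,
\begin{equation}\label{away}
\Theta_B\le1-3\delta_0\quad\text{on }Q\cap\{|(\bar t,\bar x)|\ge\varrho_0\}.
\end{equation}

\step2 Consider the following symmetric convex conditions on the noise:
\begin{itemize}
\item $|\X^{\rm hi}|\le B^{-7}$, $|\X^{\rm lo}|\le R^2(|q|+1/B)$ and $|\X^{\rm lo}|\le\delta_0H$ on $Q$;
\item $|\bar\partial^a\partial_y^{a'}\X^{\rm lo}|\le R^4$ on $\{|(\bar t,\bar x)|\le1,\ |y|\le1\}$, for $|a|\le k_0+1$ and $|a'|\le2$;
\item $|\bar\partial^a\X^{\rm lo}|\le H$ on $\{|(\bar t,\bar x)|\le1,\ y=0\}$, for $|a|\le3$.
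\end{itemize}
By Proposition \ref{pshape}(b), $Q$ has diameter at most $C_m$ in the canonical metric of $\X^{\rm lo}$, and it is covered by $CB^{m+1}\varrho^{-d-1}$ balls of radius $\varrho$. Dudley's bound gives $E\sup_Q|\X^{\rm lo}|\le C_m\sqrt{\log B}+C$. We now fix the constant $C_*$ in \eqref{A}, independently of $d$, so that $\sup_Q|\X^{\rm lo}|\le\delta_0H$ with probability at least $3/4$. By Proposition \ref{pshape}, the other conditions hold with probability $1-o(1)$.

We add the conditions that each component of $\cJ(\X^{\rm lo})$ is at most $B^{-2}$, and each component of $\cJ'(\X^{\rm lo})$ at most $\theta^2$, in absolute value. We use two facts about centred Gaussian measures (see \cite{LS}). A symmetric convex set and a symmetric strip are non-negatively correlated (Khatri--\v Sid\'ak). Translating a symmetric set by a shift of norm $a$ multiplies its measure by at least $e^{-a^2/2}$. It follows that the noise minus the shift of Step 1 satisfies all the conditions with probability at least
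\[
\tfrac12\,e^{-C_mH^2}(cB^{-2})^{n_0}(c\,\theta^2R^{-2})^{2d}\ge B^{-C_m-5\kappa d}\ge B^{-d/40},
\]
provided that $d$ is large in terms of $m$. We now show that $c$ is fertile on this event. The bound \eqref{F1} and the bound $|\X^{\rm hi}|\le B^{-6}$ are immediate.

\step3 Near the origin, the derivatives $\bar\partial^a\partial_y^{a'}\Xi$ considered in Step 2 are $O(R^4)$. Since $\X^{\rm lo}$ and $q$ are free waves there, $(\partial_{\bar t}^2-\Delta_{\bar x})\Xi=O(R^4B^{-2})$, together with its $\bar\partial$-derivatives of order at most $k_0$.

Let $\mathcal Y$ be the space of those $y_0\in\R^{d-m}$ for which $\cJ(y_0\cdot\nabla_y\Xi)=0$. Its dimension is at least $d-m-n_0$. Let $y_0\in\mathcal Y$ with $|y_0|\le B^{-3/4}$. At $(0,0,y_0)$, the derivatives of $\Xi-\mathsf P$ listed in $\cJ$ are $O(R^4B^{-3/2})$. By the approximate wave equation, so are all its $\bar\partial$-derivatives of order at most $k_0$. Since $\theta^{k_0}\le B^{-2}$,
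\[
\Xi(\bar t,\bar x,y_0)=\mathsf P+O(B^{-5/4})\qquad\text{for }|(\bar t,\bar x)|\le200\theta .
\]
In the same range, the bound on $\cJ'$ gives $\nabla_y\Xi(\bar t,\bar x,0)=\mathsf M\bar x+O(R^4\theta^2)$, where $\mathsf M$ is a matrix of norm $O(R^4)$. Hence, for $|y-y_0|\le20\theta/B$,
\begin{align*}
\Xi&=\mathsf P+(y-y_0)\cdot\mathsf M\bar x+O(R^4\theta^3/B)\\
&=1-m\bar t^{\,2}-B^2\Big|x-\frac{\mathsf M^{T}(y-y_0)}{2B}\Big|^2+O(R^4\theta^3/B).
\end{align*}
Up to an error $O(R^8B^{-2})$, the linear map $(x,y)\mapsto x-\mathsf M^Ty/(2B)$ consists of the first $m$ rows of a rotation. This rotation and the centre $(0,y_0)$ define a frame of generation $j+1$, which we round to a frame $c'$ of the net. Since $\bar t=\theta(t'-99)$, we obtain
\[
\Xi=1-\theta^2q_*+\theta^2q(t',x')+O(R^4\theta^3/B)\quad\text{on }Q(c').
\]
As $A\theta^2=w'B'$ and $CR^4\theta B'/B\le\theta^{1/2}\le\rho'^3/2$, \eqref{F2} follows from \eqref{Xi}.

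Let $y_0$ run over a maximal $B^{-7/8}$-separated subset of $\mathcal Y\cap\{|y_0|\le B^{-3/4}\}$. We get at least $B^{(d-m-n_0)/8}$ frames, and for large $d$ they form a spread family.

\step4 It remains to prove \eqref{F3}. The time $t_{j+1}$ corresponds to $\bar t=-101\theta$, so we consider points of $\cK(c')$ with $t\ge-2$ and $\bar t\le-101\theta$. If $|(\bar t,\bar x)|\ge\varrho_0$, then $\Xi\le1-\delta_0$ by \eqref{away}. Otherwise $|y|\le3B^{-3/4}$. At $y=0$, the third $\bar\partial$-derivatives of $\Xi$ are bounded by $\|\Theta\|_{\mathcal C^3}+2$. By the choice of $\varrho_0$,
\[
\Xi\le1-0.99\,m\bar t^{\,2}+B^{-1/2}\le1-\theta^2(q_*+1).
\]
In both cases, the right-hand side of \eqref{Xi} is at most $-A\theta^2/2=-w'B'/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The event $\Omega_c$ that $c$ is fertile depends only on the noise in $Q(c)$. Let $c$ and $\tilde c$ be distinct cells of the family. In units of $\ell_j$, the Riesz kernel and each of its derivatives are $O(B^{-\beta/20})$ on the difference of their spatial sections. Since the norm of $\hat\varphi$ in $L^2(\mu)$ dominates $c\|\varphi\|_{H^{-d}}$, the correlation between a Wiener integral over $Q(c)$ and one over $Q(\tilde c)$ is at most $\varrho=CB^{-\beta/20}$. Nelson's hypercontractivity theorem (see \cite[Chapter 5]{Ja}) and Proposition \ref{pfert} give
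\[
P(\Omega_c\cap\Omega_{\tilde c})\le\big(P(\Omega_c)P(\Omega_{\tilde c})\big)^{1/(1+\varrho)}\le(1+C\varrho\log B)\,P(\Omega_c)P(\Omega_{\tilde c}).
\]
The expected number of fertile cells is at least $B^{d/40}$. By Chebyshev's inequality, the probability that there is none is at most $B^{-d/40}+C\varrho\log B$.
\end{proof}

\section{Application to the stochastic wave equation}\label{s5}

We can now state the main results.

\begin{theorem}\label{tsystem}
Fix $\beta\in\,]0,1[$ and let $\nu=2$. There are $d_0\in\mathbb N$ and $a>0$ with the following property. For all $d\ge d_0$, $T>0$ and $\delta>0$, there is a smooth $\sigma$, with bounded derivatives of all orders and $\sup|\sigma-{\rm Id}|\le\delta$, such that almost surely there is a point $(t_\infty,z_\infty)\in\,]0,T[\times\R^d$ for which the solution of \eqref{eq} is continuous in the cone $\{|z-z_\infty|<t_\infty-t\}$ and satisfies
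\[
|u(t,z)|\ge(t_\infty-t)^{-a}
\]
at all points of this cone close to its vertex.
\end{theorem}

\begin{theorem}\label{tscalar}
Fix $\beta\in\,]0,1[$ and $k\ge1$, and let $\nu=1$. There is $d_0\in\mathbb N$ such that for each $d\ge d_0$ there is $p<\infty$ with the following property. For all $T>0$ and $\delta>0$, there is $\sigma\in\mathcal C^k(\R)$, with $\sigma-1$ compactly supported and $\|\sigma-1\|_{\mathcal C^k}\le\delta$, such that almost surely the solution of \eqref{eq} does not belong to $L^p_{\rm loc}(]0,T[\times\R^d)$.
\end{theorem}

In Theorem \ref{tsystem}, $u$ is understood up to a Lebesgue null set. In both theorems $\sigma$ is given by \eqref{sigma}, with $7\ell_1<T$.

The events in question are invariant under spatial translations of the noise. These translations are ergodic, because $\mu$ has no atoms. It is therefore enough to show that the events have positive probability, and we may do this under an equivalent measure. Let $\Box=\partial_t^2-\Delta$. Since $\mathbf 1_{\{t\le t_1\}}\Box\zeta\in\cH$, the Cameron--Martin theorem allows us to replace \eqref{eq} by
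\begin{equation}\label{shifted}
\Box u=\sigma(u)\big(\dot F+\mathbf 1_{\{t\le t_1\}}\Box\zeta\big).
\end{equation}

We define random cells by induction, starting from the family $\cC_1$. Suppose that $c_1,\dots,c_{j-1}$ and a spread family $\cC_j$ have been defined and are $\cF_{t_j}$-measurable. If $\cC_j$ contains no fertile cell, we stop. Otherwise, let $c_j$ be its first fertile cell in some fixed order, and take the first spread family of frames $c'$ provided by its fertility. Equip each such frame with the first polynomial of the net for which
\begin{equation}\label{choice}
\Big|\zeta+Z(t_{j+1},z_{c'})+\sum_{i\le j}Y_ie_{i+1}-\phi_{c'}\Big|\le\tau_{j+1}/2\quad\text{on }Q(c'),
\end{equation}
or with the polynomial $0$ if there is none. This defines $\cC_{j+1}$. Both $c_j$ and $\cC_{j+1}$ are $\cF_{t_{j+1}}$-measurable.

\begin{prop}\label{pcascade}
With probability at least $1/2$, the construction never stops, and for all $j\ge0$ and $c'\in\cC_{j+1}$ the chain $(c_1,\dots,c_j,c')$ is tuned and the solution of \eqref{shifted} satisfies $u=v^j$ a.e.\ on $\cK(c')\cap\{t\le t_{j+1}\}$.
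\end{prop}

\begin{proof}
{\it Step 1.} The fertility of a fixed cell of generation $j$ is independent of $\cF_{t_j}$. By Theorem \ref{t2}, the construction stops with probability at most $\sum_jB_j^{-\beta/40}$. The following properties hold w.o.p.\ in $1/\ell_j$:
\begin{itemize}
\item the conclusions of Theorem \ref{t1};
\item $\|Y_i(t)\|_2+\|\partial_tY_i(t)\|_{H^{-1}}\le1/\ell_j$, for all $t$, all $i\le j$ and all chains of length $j$;
\item in $\{|z|\le2\}$, the oscillation of $Z$ on sets of diameter $30\ell_j$ is at most $\ell_j^{1/2}$, and $|I[\mathbf 1_{\{t>t_j\}}]|\le\ell_j^{1/2}$ up to time $t_j+6\ell_j$.
\end{itemize}
The last property holds because the Gaussian variables involved have variance $O(\ell_j^{2-\beta})$. If $\ell_1$ is small, then with probability at least $1/2$ the construction never stops and these properties hold for every $j$. We work on this event.

\step2 We prove by induction that the chains are tuned. This is clear for the cells of $\cC_1$, on which $\zeta=\phi_c$. Suppose that $(c_1,\dots,c_j)$ is tuned, and let $c'\in\cC_{j+1}$.

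Let $N=\Lambda_j\theta_j^{-1/2}$. After time $t_{j+1}$, the $S_NY_i$ are band-limited free waves. Hence the space-time derivatives of order $a$ of $\zeta+\sum_{i\le j}S_NY_ie_{i+1}$ are at most $C_a\ell_j^{-d}N^a$. Since $N\ell_{j+1}=\theta_j^{1/2}$, this function is within $\ell_j$ of its Taylor polynomial of degree $r$ on $Q(c')$. By Theorem \ref{t1}(iii), there is a polynomial $\pi$ of degree at most $r$ for which \eqref{choice} holds with $\tau_{j+1}/4$ on the right-hand side.

By Theorem \ref{t1}(ii),
\begin{equation}\label{vW}
|v^j-W_{c_j}|\le\tau_j+A_jB_j^{-3}\le w_{j+1}\rho_{j+1}^3\quad\text{on }Q(c_j).
\end{equation}
Together with \eqref{F2}, this gives $|\pi\cdot e_{j+1}|\le3\rho_{j+1}^3$. If $\nu=2$, we must also consider the other component. On $Q(c')$ we have $B_j|q-q_0|\le C\theta_j$ in the coordinates of $c_j$, so \eqref{vW} and \eqref{pi} give
\[
|\pi\cdot e_j|\le C\theta_j+\rho_j^2+2\rho_{j+1}^3\le\rho_{j+1}.
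\]
Thus $\pi$ satisfies \eqref{pi}, and a polynomial of the net satisfies \eqref{choice}. By the bound on the oscillation of $Z$ and Theorem \ref{t1}(i), the chain $(c_1,\dots,c_j,c')$ is tuned.

\step3 We claim that
\begin{equation}\label{same}
\Sigma(v^j)=\sum_{i\le j}f_i(v^j)\,e_{i+1}\quad\text{on }\cK(c')\cap\{t\le t_{j+1}\}.
\end{equation}
Before time $t_1$ we have $\zeta\cdot e_1\le0$ and $|Z|\le\tau_1$, so both sides vanish. The cones are nested, and $v^j=v^{j-1}$ before time $t_j$. By induction, it suffices to consider times in $[t_j,t_{j+1}]$. There $|z|\le3$ in the coordinates of $c_j$, and
\begin{equation}\label{driver}
\big|(v^j-a_j)\cdot e_j-w_jB_jq\big|\le\tfrac1{10}w_j(1+|B_jq|).
\end{equation}
For $\nu=2$ this follows from \eqref{vW}, since $e_j\cdot e_{j+1}=0$. For $\nu=1$ we also use \eqref{F1} and the bound $A_j\le\theta_jw_jB_j$.

By \eqref{driver}, the $j$-th bump vanishes at $v^j$ unless $|B_jq|\le2$, and in that case $\chi=1$. Also, $(v^j-a_j)\cdot e_j\ge-Cw_jB_j$. For $i<j$, the quantity $(a_j-a_i)\cdot e_j$ exceeds both $4w_i$ and $A_{j-1}/2=w_jB_j\theta_{j-1}^{-2}/2$, so the earlier bumps vanish at $v^j$. Finally, \eqref{F3} and \eqref{vW} give $(v^j-a_{j+1})\cdot e_{j+1}\le-2w_{j+1}$. Since the coordinates of $a_i$ increase with $i$, the later bumps and the side bumps vanish at $v^j$ as well. This proves \eqref{same}.

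Now fix a deterministic chain, and stop at the first time at which \eqref{same} fails on a set of positive measure. In the cones considered, $\Box\zeta=0$ after time $t_1$. Up to the stopping time, $v^j$ therefore solves \eqref{shifted} in $\cK(c')$. The local form of \eqref{iso} and Gronwall's lemma show that $u=v^j$ there almost surely. There are countably many chains, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tsystem}]
Take $k=1$. On the event of Proposition \ref{pcascade}, the centres of the cells $c_j$ converge to a point $z_\infty$. The backward cone with vertex $(t_\infty,z_\infty)$ is contained in every $\cK(c_j)$. In this cone, $u$ coincides up to time $t_{j+1}$ with the continuous function $v^j$. For $j\ge2$ and $t\in[t_j,t_{j+1}]$, \eqref{driver} gives
\[
u\cdot e_j\ge A_{j-1}/4\ge B_j\ge\ell_{j+1}^{-3/m}\ge(t_\infty-t)^{-3/m}.
\]
This proves the theorem with $a=3/m$.
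\end{proof}

\begin{proof}[Proof of Theorem \ref{tscalar}]
When $\nu=1$, the solution stays bounded along the cascade. The large values come from the side bumps, which are much higher than the main ones and are crossed a little later.

Let $j\ge2$, and let $c$ be the first cell of $\cC_j$, whether fertile or not. Let $U$ be the free wave issued from the data of $u$ at time $t_j$. Let $\Omega_j\in\cF_{t_j}$ be the event that $\cC_j$ is defined and that $|U-\phi_c|\le2\tau_j$ a.e.\ on $\cK(c)\cap\{t\ge t_j\}$. On the event constructed in Proposition \ref{pcascade}, we have $U=v^{j-1}-I[\mathbf 1_{\{t>t_j\}}]$ in this region, so $\Omega_j$ occurs for every $j$.

We condition on $\cF_{t_j}$, assume that $\Omega_j$ occurs, drop the index $j$ and use the local coordinates of $c$. With $\epsilon=\ell^{(3-\beta)/2}\le\tau$, and integrals starting at time $-2$, we have $u=U+\epsilon I[\sigma(u)]$. By \eqref{iso}, $u-\phi_c=O(\tau)$ in mean square on the sections of $\cK$. Let $\varphi_0$ be a smooth probability density supported near the origin, and let $\varphi=B^{m+1}\varphi_0(B(t-2),Bx,y)$. Using \eqref{iso} again, we get
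\begin{equation}\label{side}
\langle u,\varphi\rangle=\langle U,\varphi\rangle+\epsilon\,\langle I[\sigma(\phi_c)],\varphi\rangle+\mathcal R,\qquad\|\mathcal R\|_{L^2(\Omega)}\le C\epsilon\tau B^{m/2}.
\end{equation}

The middle term is Gaussian. To bound its standard deviation $\varsigma$ from below, we compute its response to the shift $B^{1/2}g(B(s-1))\Upsilon(z)$, whose norm is bounded. Here $\Upsilon$ is smooth, equal to $1$ for $|z|\le2$ and supported in $\{|z|\le3\}$. On the support of this shift, $|q-q_1|\le9$, so that
\[
\sigma(\phi_c)=1+w^{k+1}\psi\big(B(q-q_1)+\pi_c\big).
\]
The constant $1$ contributes $O(1)$ to $\langle I[\sigma(\phi_c)],\varphi\rangle$. To the second term, multiplied by $\Upsilon$, we apply the computation leading to \eqref{kir} and \eqref{resp}, with $\eta=0$, the time translated by $2$, and $200m$ replaced by $196m$. For suitable $g$ and $\varphi_0$, it contributes $(c+o(1))w^{k+1}B^{n-1/2}$ with $c>0$. Since $B^{m/2}=\ell^{-2}$ and $w^{k+1}=\ell^{0.03\gamma}$,
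\[
\varsigma\ge c\,\epsilon\,w^{k+1}B^{m/2-2}\ge\ell^{-1/3},\qquad\|\mathcal R\|_{L^2(\Omega)}\le\ell^{\gamma/2}\varsigma .
\]
By \eqref{side}, the conditional probability that $|\langle u,\varphi\rangle|\le\ell^{\gamma/4}\varsigma$ is at most $C\ell^{\gamma/4}$.

By the Borel--Cantelli lemma, almost surely on $\bigcap_j\Omega_j$ we have $|\langle u,\varphi\rangle|\ge\ell_j^{-1/4}$ for all large $j$. On the other hand, H\"older's inequality in the original coordinates gives
\[
|\langle u,\varphi\rangle|\le C\,\ell_j^{-(d+6)/p}\,\|u\|_{L^p([\ell_1,7\ell_1]\times\{|z|\le2\})}.
\]
The last norm is therefore infinite for $p>4(d+6)$.
\end{proof}

\begin{corol}
In the setting of Theorem \ref{tsystem} or Theorem \ref{tscalar}, the solution has no continuous modification on $[0,T]\times\R^d$. Moreover, for all large $p$ and every $z$,
\[
\int_0^TE\big(|u(t,z)|^p\big)\,dt=\infty .
\]
\end{corol}

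\begin{proof}
In both cases \eqref{main} holds for large $p$. Two jointly measurable modifications agree almost everywhere, almost surely, which gives the first statement. By stationarity, the integral does not depend on $z$. If it were finite, $u$ would belong to $L^p_{\rm loc}$ almost surely.
\end{proof}

\begin{remark}
The papers \cite{DM,DS1} assume that $|\sigma(u)|\le C|u|$ and that the initial data lie in $L^2$-Sobolev spaces. The proof of Theorem \ref{tscalar} uses only the values of $\sigma$ on $[-1,1]$ and the fact that $\sigma$ is bounded and Lipschitz. We may therefore translate $\sigma$ by $2$ and cut it off smoothly near $0$, take a smooth compactly supported initial position equal to $2$ on $\{|z|\le3\}$, and take zero initial velocity. In that setting, the conclusion of Theorem \ref{tscalar} holds with positive probability. Thus the $L^2$-Sobolev regularity proved in \cite{DS1} has no $L^p$ counterpart valid for all $p$ and all dimensions.
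\end{remark}

\end{document}
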